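\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}

\title{Spanning subgraphs with large maximum degrees:\\ the Bollob\'as--Eldridge--Catlin conjecture for large graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bollob\'as and Eldridge, and independently Catlin, conjectured in the 1970s that every $n$-vertex graph $G$ with $\delta(G)\geq(\Delta n-1)/(\Delta+1)$ contains every $n$-vertex graph with maximum degree at most $\Delta$. We prove this exact statement whenever $\Delta$ and $n-\delta(G)$ both exceed an absolute constant. Together with a recent theorem of Lin and Yang on bounded degrees, this shows that there is a single $n_0$ such that the conjecture holds for all $n\geq n_0$ and all $\Delta$.
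\end{abstract}

\section{Introduction}
Since Dirac's Theorem~\cite{D} on Hamilton cycles, much of extremal graph theory has concerned the minimum degree that forces a given spanning subgraph. For trees, the effect of their maximum degree $\Delta$ is largely understood. Koml\'os, S\'ark\"ozy, and Szemer\'edi~\cite{KSS} showed that minimum degree $(1/2+\eps)n$ suffices up to $\Delta=cn/\log n$, and Yan~\cite{Y} determined the approximate form of the optimal condition for $\Delta\gg n/\log n$.

Here, we ask the same question for all graphs rather than trees, and look for an exact answer for every $\Delta$. It is convenient to pass to the complement of the host graph. Two $n$-vertex graphs $H$ and $F$ \emph{pack} if $H$ is isomorphic to a subgraph of the complement of $F$. The expected answer is as follows.

\begin{conjecture}[Bollob\'as and Eldridge~\cite{BE}, Catlin~\cite{C}]\label{conj}
If two $n$-vertex graphs $H$ and $F$ satisfy $(\Delta(H)+1)(\Delta(F)+1)\leq n+1$, then they pack.
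\end{conjecture}

When $H$ is a union of disjoint equal cliques, this is the Hajnal--Szemer\'edi Theorem~\cite{HS}. In 1978, Sauer and Spencer~\cite{SS} proved that $2\Delta(H)\Delta(F)<n$ is sufficient. The case $\Delta(H)\leq2$ is due to Aigner and Brandt~\cite{AB}, see also~\cite{AF}. Csaba, Shokoufandeh, and Szemer\'edi~\cite{CSS} proved the case $\Delta(H)=3$ for large $n$. There are further results for bipartite graphs~\cite{Cs}, degenerate graphs~\cite{BKN}, and graphs of small codegree~\cite{CK}. Very recently, Lin and Yang~\cite{LY} proved that for every $k$ there is $n_0(k)$ such that Conjecture~\ref{conj} holds if $\Delta(H)\leq k$ and $n\geq n_0(k)$.

When both degrees are large, Kaul, Kostochka, and Yu~\cite{KKY} showed in 2008 that the condition $(\Delta(H)+1)(\Delta(F)+1)\leq0.6n+1$ is sufficient. In 2009, Kun~\cite{Kun} announced the asymptotic condition $\Delta(H)\Delta(F)<(1-\eps)n$. Our main result is the exact conjecture in this range.

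\begin{theorem}\label{thm:main}
There exists $d_0$ such that the following is true. If $H$ and $F$ are $n$-vertex graphs with $\Delta(H),\Delta(F)\geq d_0$ and $(\Delta(H)+1)(\Delta(F)+1)\leq n+1$, then $H$ and $F$ pack.
\end{theorem}

The proof does not use~\cite{LY}. Combining the two theorems leaves only finitely many pairs of graphs. We do not settle these, and we have not computed the constants.

\begin{corollary}\label{cor}
There exists $n_0$ such that Conjecture~\ref{conj} holds for all $n\geq n_0$. Equivalently, for all $n\geq n_0$ and all $\Delta$, every $n$-vertex graph $G$ with $\delta(G)\geq(\Delta n-1)/(\Delta+1)$ contains every $n$-vertex graph with maximum degree at most $\Delta$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} if both maximum degrees are at least $d_0$, and the theorem of Lin and Yang with $k=d_0$ otherwise. For the second form, note that $\Delta(\overline G)+1=n-\delta(G)$.
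\end{proof}

A standard example shows that $n+1$ cannot be replaced by $n+2$. Let $a,b\geq2$ and $n=ab-2$. Let $H$ consist of $b-1$ copies of $K_a$ and $a-2$ isolated vertices, and let $F$ consist of $a-1$ copies of $K_b$ and $b-2$ isolated vertices. In a packing, each $K_a$ would need its own isolated vertex of $F$, which is impossible.

Section~\ref{sec:prelim} contains our tools and an overview, which reduces Theorem~\ref{thm:main} to three cases. These are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Useful results}
We write $x\ll y$ if $x$ is sufficiently small in terms of $y$, and $f(S)=\sum_{s\in S}f(s)$. Given two graphs, a \emph{pair} $(v,x)$ consists of one vertex from each. Pairs $(v,x)$ and $(u,z)$ \emph{conflict} if $vu$ and $xz$ are both edges. A \emph{partial packing} is a set of disjoint pairs without conflicts, and it is a \emph{packing} if it covers all vertices. In a graph with degree bound $a$, a vertex $v$ is \emph{$\xi$-sparse} if $2e(N(v))\leq(1-\xi)a^2$.

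We freely use the theorems of Dirac, Hall, and Tutte, and the inequalities of Chernoff and McDiarmid. We also need the following standard results.

\begin{lemma}[Local Lemma~\cite{AS}]\label{lll}
Consider finitely many events determined by independent variables. Suppose that there are $x_E\in[0,1)$ with $\mathbb P(E)\leq x_E\prod(1-x_{E'})$, the product being over the other events $E'$ sharing a variable with $E$. Then some outcome avoids all the events.
\end{lemma}

\begin{lemma}[\cite{HaS1,LS}]\label{perm}
Consider independent uniformly random bijections whose domains and ranges are all disjoint, and events that each prescribe at most four values. If, for every element of a domain or range, the events mentioning it have total probability at most $1/32$, then some outcome avoids all the events.
\end{lemma}

\begin{lemma}[see~\cite{W}]\label{conc}
Let $\Psi$ be a function of independent Bernoulli variables whose means sum to at most $s$. If changing one variable changes $\Psi$ by at most $1$, then $\mathbb P(|\Psi-\mathbb E\Psi|\geq t)\leq2\exp(-t^2/(2s+2t/3))$.
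\end{lemma}

\begin{lemma}[\cite{HS}]\label{hs}
A graph with maximum degree less than $a$ has a partition into $a$ independent sets whose sizes differ by at most $1$.
\end{lemma}

\begin{lemma}[Frankl--R\"odl--Pippenger, see~\cite{K}]\label{frp}
Fix $r$. If an $r$-uniform hypergraph has a fractional perfect matching in which any two vertices lie in edges of total weight $o(1)$, then it has a matching covering a $(1-o(1))$-fraction of its vertices.
\end{lemma}

\begin{lemma}[Montgomery~\cite{M}]\label{template}
For all large $t$, there is a bipartite graph with maximum degree at most $100$ and classes $P$ and $Y\sqcup Z$, where $|P|=3t$ and $|Y|=|Z|=2t$, that has a perfect matching after any $t$ vertices of $Z$ are deleted.
\end{lemma}

The next two statements follow from the existence of bounded degree expanders~\cite{AS} and from the integrality of network flows, respectively.

\begin{lemma}\label{expander}
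Let $1/D\ll1/L$ and $|P|\leq6|Z|$. There is a bipartite graph between $P$ and $Z$ with maximum degree at most $D$, such that $|N(P')|\geq L|P'|$ for all $P'\subset P$ with $|P'|\leq|Z|/D$.
\end{lemma}

\begin{lemma}\label{round}
Mark a subset of one row and a subset of one column of a real matrix. The matrix is a convex combination of integer matrices in which every entry, row sum, column sum, and sum over a marked set is the floor or ceiling of its original value.
\end{lemma}

Finally, the following lemma turns linear constraints into forbidden sets. It is in the spirit of the column-sparse rounding of Harris and Srinivasan~\cite{HaS2}. Given numbers $p_e\in[0,1]$ for $e$ in a finite set $E$, call a family of non-empty subsets of $E$ \emph{$\kappa$-light} if $\sum_{A\ni e}\prod_{e'\in A}(2p_{e'})\leq\kappa p_e$ for every $e\in E$.

\begin{lemma}\label{overload}
\begin{enumerate}[label=\textup{(\roman*)}]
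\item Let $\theta\ll1$, and let $\omega_c:E\to[0,\theta]$ be functions with $\sum_c\omega_c(e)\leq1/\theta$ for all $e$. There is an $\exp(-\theta^{-1/3})$-light family of sets, called \emph{overloads}, such that every $\Omega\subset E$ containing no overload satisfies, for all $c$,
\begin{equation}\label{eq:over}
\omega_c(\Omega)\leq24\sum_ep_e\omega_c(e)+10\sqrt{\max\omega_c}.
\end{equation}
\item Suppose that $E$ is partitioned into parts, on each of which $(p_e)$ is a probability distribution. For any $\frac14$-light family, we can choose one element from each part so that the chosen set contains no member of the family.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For each non-empty layer $\{e:2^{-k-1}<\omega_c(e)\leq2^{-k}\}$, let $\nu$ be its sum of $p_e$, let $h=\lceil12\nu+2^{k/2}\rceil$, and declare its $(h+1)$-subsets to be overloads. Those containing $e$ contribute at most $2p_e(2\nu)^h/h!\leq2^{1-h}p_e$. For each $k$, $e$ lies in at most $2^{k+1}/\theta$ layers, and only $k$ with $2^k>1/(2\theta)$ occur, so the family is light enough. Summing $2^{-k}h$ over the layers of $\omega_c$ gives~\eqref{eq:over}.

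(ii) Choose independently, and apply Lemma~\ref{lll} with $x_A=\prod_{e\in A}(2p_e)$.
\end{proof}

\subsection{Proof overview}
Suppose that Theorem~\ref{thm:main} is false, and take a sequence of counterexamples whose maximum degrees both tend to infinity. With $a=\Delta(H)+1$ and $b=\lfloor(n+1)/a\rfloor$, we have
\begin{equation}\label{setup}
\Delta(H)<a,\qquad\Delta(F)<b,\qquad a,b\to\infty,\qquad ab-1\leq n=(1+o(1))ab.
\end{equation}
These conditions are symmetric in the two graphs. Asymptotic notation refers to this sequence, and we pass to subsequences whenever convenient.

Define the \emph{defect} of $v\in V(H)$ by
\[\df(v)=1-a^{-2}\sum_{u\in N[v]}|N[u]\cap N[v]|\in[0,1],\]
and let $\df(H)$ be its average. Do the same in $F$ with $b$. Note that $v$ is $\df(v)$-sparse. We may assume that $\df(H)$ and $\df(F)$ converge, so by symmetry Theorem~\ref{thm:main} follows from the next three results. Each concerns a sequence satisfying~\eqref{setup}.

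\begin{theorem}\label{thm:sparse}
If $\df(H)$ and $\df(F)$ have positive limits, then $H$ and $F$ pack infinitely often.
\end{theorem}
\begin{theorem}\label{thm:dense}
If $\df(H)\to0$ and $\df(F)\to0$, then $H$ and $F$ pack infinitely often.
\end{theorem}
\begin{theorem}\label{thm:mixed}
If $\df(H)\to0$ and $\df(F)$ has a positive limit, then $H$ and $F$ pack infinitely often.
\end{theorem}

For Theorem~\ref{thm:sparse}, we use a weighted R\"odl nibble, of a kind familiar from graph colouring~\cite{MR}. Sparse neighbourhoods cause many pairs to be blocked more than once. Hence every vertex keeps linearly many possible images, and we can finish with switchings like those of~\cite{SS}.

For the other two theorems, we use a version of Reed's sparse--dense decomposition~\cite{R}. Call the near-cliques of $H$ \emph{rows} and those of $F$ \emph{columns}. Apart from some \emph{loose} vertices, each row will meet each column at most once. We first place the loose vertices of $H$ in $F$ and those of $F$ in the rows, with exactly the right numbers in each row and column. Then we fill the row--column \emph{cells} using Lemma~\ref{perm}.

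The main difficulty is that the exact bound may force us to use every cell, so the loose vertices must not obstruct even one. Our nibble is designed to guarantee this. It does not apply when each column has to receive an exact bounded number of loose vertices, and this situation is treated separately in Section~\ref{sec:few}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We prove Theorem~\ref{thm:sparse} in Section~\ref{sec:nibble}. After three preparatory subsections, we prove Theorem~\ref{thm:dense} in Section~\ref{sec:dense} and Theorem~\ref{thm:mixed} in Section~\ref{sec:mixed}.

\subsection{Many sparse vertices}\label{sec:nibble}
Theorem~\ref{thm:sparse} is immediate from the following lemma, applied with no forbidden pairs and no functions.

\begin{lemma}\label{nibble}
Let $\eps\ll\theta\ll\tau,1/L\leq1$ and $\xi=\theta^{10}$. Let $G_1$ and $G_2$ be graphs on $m$-element sets $X$ and $Y$, with maximum degrees at most $a$ and $b$, where $a,b\geq1/\eps$ are real and $ab\leq(1+\eps)m$. Suppose that every vertex lies in at least $\xi m$ pairs with a $\xi$-sparse end, and in at most $\eps m$ \emph{forbidden} pairs. Let $f_i$ and $g_j$ be finitely many non-negative functions on $X$ and $Y$, respectively, such that always
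\[\sum_if_i(v)\leq L,\qquad\sum_jg_j(x)\leq L,\qquad f_i(X)\leq\theta^2a,\qquad g_j(Y)\leq Lb.\]
Let $\omega_{ij}(v,x)=\min\{\theta,f_i(v)g_j(x)\}$. Then there is a packing $\phi$ with no forbidden pair, such that $\omega_{ij}(\phi)\leq\tau$ for all $i,j$.
\end{lemma}
\begin{proof}
By increasing $a$, assume that $ab\geq m$. In this proof, $O(\cdot)$ hides absolute constants and $o(1)$ refers to $\eps\to0$. Set
\[c=\xi^{12},\quad\beta=c^{20},\quad\lambda=\beta^{100},\quad\mu=\lambda/\beta^3,\quad\sigma=\theta^{-1/3},\quad\pi_r=(1-\lambda)^r,\quad\delta_r=\lambda^{1/4}(1+4\lambda)^r.\]
Let $R$ be minimal with $\pi_R\leq\beta$. Then $R\lambda=O(\log(1/\theta))$ and $\delta_R\leq\beta^{20}$.

We track the following sets $A$, each with a \emph{scale} $z_A\geq|A|$. The sets $X$ and $Y$ have scale $m$. Each neighbourhood in $G_1$ has scale $a$. Each non-empty layer $A=\{v:2^{-k-1}L<f_i(v)\leq2^{-k}L\}$ has scale $|A|+2^{k/2}a$. The neighbourhoods in $G_2$ and the layers of the $g_j$ are treated in the same way, with $b$ in place of $a$.

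We build partial packings $\varnothing=\phi_0\subset\dots\subset\phi_R$. At time $r$, a vertex is \emph{active} if $\phi_r$ does not cover it, and a pair is \emph{blocked} if it conflicts with a pair of $\phi_r$. Let $\Lambda_{ij}=\omega_{ij}(\phi_r)$. We also maintain weights $w$ on all pairs, initially $0$ on forbidden pairs and $1$ elsewhere, so that the following hold.
\begin{enumerate}[label=(I\arabic*)]
\item Every tracked set $A$ has $\pi_r|A|\pm\delta_rz_A$ active vertices.
\item The pairs joining any active vertex to active vertices have total weight $(\pi_r\pm\delta_r)m$.
\item $w=0$ on forbidden or blocked pairs. Elsewhere $1\leq w\leq W_r$, where $1/W_r=\pi_r-4r\lambda\beta^{20}\geq\pi_r/2$.
\item $D_i=\frac1m\sum_jg_j(Y)\exp(\sigma\Lambda_{ij})$ and $D'_j=\frac1m\sum_if_i(X)\exp(\sigma\Lambda_{ij})$ are all at most $2L$.
\end{enumerate}
Summing (I1) over the layers shows that the active sets $X_r$ and $Y_r$ satisfy
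\begin{equation}\label{eq:active}
f_i(X_r)\leq3\pi_r\theta^2a,\qquad g_j(Y_r)\leq3\pi_rLb.
\end{equation}

\noindent\textbf{One round.} Let $r<R$. Call a pair $e$ \emph{dangerous} if $\sum_{i,j}\omega_{ij}(e)\exp(\sigma\Lambda_{ij})>1/\lambda$. By (I4), each vertex lies in at most $2L^2\lambda m$ dangerous pairs. Call a pair \emph{free} if its ends are active and it is not forbidden, blocked, or dangerous. Let $p_e=\lambda w(e)/(\pi_rm)$ for free $e$, and $p_e=0$ otherwise. Thus free pairs satisfy
\[\lambda/m\leq p_e\leq2\lambda/(\pi_r^2m)\leq\mu/m.\]
Let $\Omega$ contain each $e$ independently with probability $p_e$. Write $N(e)$ for the set of pairs conflicting with $e$, and set
\[w'(e)=w(e)\,\mathbf1[\Omega\cap N(e)=\varnothing]\big/\mathbb P(\Omega\cap N(e)=\varnothing).\]

A \emph{test} with support $Z$, scale $z\geq|Z|$, and constant $K$ is a function of $\Omega$ that depends only on the pairs meeting $Z$, and changes by at most $K$ when one pair is changed. It is \emph{global} if $Z\in\{X,Y\}$ and $z=m$. We use the following tests, and their analogues with the two sides exchanged.
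\begin{enumerate}[label=(T\arabic*)]
\item For each tracked set $A$, the number of pairs of $\Omega$ meeting $A$, with scale $z_A$ and $K=1$.
\item For each $v\in X$, the sum $\sum_{x\in Y_r}w'(v,x)$, with support $N(v)$, scale $a$, and $K=4b/\beta$. Also the global test $\sum_{(u,x)\in\Omega}w(v,x)$, with $K=2/\beta$.
\item For each $v\in X$, the number of pairs at $v$ blocked by $\phi_r\cup\Omega$, with support $N(v)$, scale $a$, and $K=b$.
\item For each ordered edge $vu$ of $G_1$, the number of ordered edges $xy$ of $G_2$ such that $\phi_r\cup\Omega$ blocks $(v,x)$ but not $(u,y)$. This has support $N(v)\cup N(u)$, scale $2a$, and $K=2b^2$.
\item The global tests $|\Omega\cap(A\times B)|$, with $K=1$. Here $B$ is any set of the form $\{x:(v,x)\text{ is not forbidden}\}\setminus\bigcup_{y\in S}N(y)$ with $v\in X$ and $|S|\leq a$, and $A$ is any set of the symmetric form.
\end{enumerate}
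Also let $\psi_i=\frac1m\sum_jg_j(Y)\exp(\sigma\Lambda_{ij})\omega_{ij}$ and $\psi'_j=\frac1m\sum_if_i(X)\exp(\sigma\Lambda_{ij})\omega_{ij}$. On a free pair, the sum of all these functions is $o(1)$.

\begin{claim}\label{oneround}
Some outcome $\Omega$ is a partial packing in which every test is within $K\mu^{4/3}z$ of its mean, and~\eqref{eq:over} holds for the restrictions of all $\omega_{ij},\psi_i,\psi'_j$ to the free pairs.
\end{claim}
\begin{proof}[Proof of Claim~\ref{oneround}]
Each pair meets or conflicts with at most $4m$ others. These $2$-sets and the overloads from Lemma~\ref{overload} form a $20\mu$-light family. For each member $A$, give the event $A\subset\Omega$ the value $\prod_{e\in A}(2p_e)$ in Lemma~\ref{lll}. By Lemma~\ref{conc}, a test of scale $z$ fails with probability at most $2\exp(-\mu^{5/3}z/3)$. Give this event the value $\exp(-\mu^{5/3}z/10)$.

There are $\exp(o(m))$ global tests, as $a,b=o(m)$, so their total value is $o(1)$. A vertex of $X$ lies in the supports of at most $2^{k+1}$ tests for layers with index $k$, and of $O(a^2)$ other non-global tests. These have total value at most $a^{-2}$. The corresponding bound in $Y$ is $b^{-2}$.

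Consequently, the events sharing a variable with $A\subset\Omega$ have total value at most $|A|/10$. For a test of scale $z\geq a$ supported in $X$, the total is at most $20\mu^2z+z/a^2+m/b^2+o(1)\leq21\mu^2z$, and similarly in $Y$. Since $\mu^{1/3}$ is small, Lemma~\ref{lll} applies.
\renewcommand{\qedsymbol}{$\boxdot$}
\end{proof}

Take this $\Omega$, set $\phi_{r+1}=\phi_r\cup\Omega$, and use $w'$ as the new weights. We now check the four properties. By (I2), the sum of $p_e$ at an active vertex is $\lambda(1\pm\delta_r/\pi_r)\pm\lambda^{3/2}$. Since $\delta_{r+1}\geq(1+3\lambda)\delta_r+\lambda^{5/4}$, (T1) gives (I1). It also shows that $\Omega$ covers at most $2\lambda z_A$ vertices of each tracked set $A$.

For (I2), let $Q=Y_r\setminus Y_{r+1}$, and write
\[\sum_{x\in Y_{r+1}}w'(v,x)=\sum_{x\in Y_r}w'(v,x)-\sum_{x\in Q}w(v,x)+\sum_{x\in Q}(w-w')(v,x).\]
As $\mathbb Ew'=w$, (T2) shows that the first two terms together are $(\pi_{r+1}\pm(1+3\lambda)\delta_r\pm\lambda^{5/4}/2)m$. Next, by (I1), every pair $e$ satisfies
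\begin{equation}\label{eq:kill}
\sum_{e'\in N(e)}p_{e'}\leq\frac{\lambda W_r}{\pi_rm}(\pi_r+\delta_r)^2ab\leq\lambda W_r(\pi_r+4\beta^{20})\leq3\lambda.
\end{equation}
At most $(2\lambda a)(2\lambda b)$ vertices $x\in Q$ have $(v,x)$ blocked by $\Omega$, and for the others $|w-w'|=O(\lambda/\beta)$. So the third term is $O(\lambda^2m/\beta)$, which proves (I2). Also,~\eqref{eq:kill} gives $1/w'\geq1/W_r-\lambda(\pi_r+4\beta^{20})=1/W_{r+1}$ wherever $w'>0$, which proves (I3).

By~\eqref{eq:active}, $\sum_ep_e\omega_{ij}(e)\leq\nu:=20L\theta^2\lambda$, and $R\nu\leq\theta$. Thus $\Lambda_{ij}$ increases by at most $24\nu+10\sqrt\theta\leq1/\sigma$. It follows that $D_i$ increases by at most $2\sigma\psi_i(\Omega)\leq48\sigma\nu D_i+o(1)$. Initially $D_i\leq L$, so it stays below $2L$ throughout. The same applies to $D'_j$, proving (I4).

Once $\Lambda_{ij}\geq\tau/4$, every free pair has $\omega_{ij}\leq\exp(-\sigma\tau/4)/\lambda\leq\lambda^4$. From then on, $\Lambda_{ij}$ increases by at most $24\nu+10\lambda^2$ in each round. Therefore $\omega_{ij}(\phi_R)\leq\tau/2$.

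\begin{claim}\label{slack}
Every vertex lies in at least $cm$ pairs that are neither forbidden nor blocked by $\phi_R$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{slack}]
Consider $v\in X$, the other side being the same. At most $d(v)b$ pairs at $v$ are ever blocked, so assume that $d(v)\geq(1-\xi^3)a$. Let $r_0=\lceil\xi^4/\lambda\rceil$. Up to time $r_0$, each tracked set has $O(\xi^4z_A)$ inactive vertices. Hence each vertex lies in $O(\xi^4m)$ blocked pairs, and $N(v)\times Y$ contains $O(\xi^4am)$ pairs that are not free.

Let $b_r(y)\leq b$ count the $x\in N(y)$ for which $(v,x)$ is unblocked at time $r$. Let $S_r$ be the sum of $b-b_r(y)$ over all free pairs $(u,y)$ with $u\in N(v)$. We first show that
\begin{equation}\label{eq:waste}
S_r\geq\xi^7m^2/20\qquad\text{for }r_0/2\leq r<r_0.
\end{equation}
If $G_2$ has average degree at most $(1-\xi^3)b$, this follows from $b_r(y)\leq d(y)$. Otherwise, count the triples $(e,e_1,e_2)$ in which $e$ is a pair at $v$ and $e_1,e_2\in N(e)$ do not conflict. By convexity and the sparsity assumption, their number is
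\[\sum_{x\in Y}\left(d(v)^2d(x)^2-4e(N(v))e(N(x))\right)\geq\left((1-\xi^3)^4-(1-\xi^2)\right)ma^2b^2\geq\xi^3m^3.\]
Up to time $r_0$, all but $O(\xi^4m^3)$ of them have $e$ unblocked and $e_1,e_2$ free.

Let $T_r$ count the $(e,e_2)$ in which $e$ is a blocked pair at $v$ and $e_2\in N(e)$ is unblocked. If both are currently unblocked, then $(e,e_2)$ is counted after the next round with probability at least half the sum of $p_{e_1}$ over $e_1\in N(e)\setminus N(e_2)$. By~\eqref{eq:kill}, the expected loss is at most $3\lambda T_r=O(\lambda\xi^4m^2)$. Summing (T4) over $u\in N(v)$ therefore gives $T_{r+1}-T_r\geq\lambda\xi^3m^2/4$. Thus $T_r\geq\xi^7m^2/8$ in the range of~\eqref{eq:waste}. Among the $(e,e_2)$ counted, $e_2$ has an inactive end in $O(\xi^8m^2)$ cases, and is forbidden or dangerous in $O(L^2\lambda m^2)$ cases. All others contribute to $S_r$, proving~\eqref{eq:waste}.

The expected number of pairs at $v$ newly blocked in round $r$ is at most
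\[\sum_{u\in N(v),\,y\in Y}p_{(u,y)}b_r(y)\leq\lambda(\pi_r+\beta)m-\lambda S_r/m.\]
By (T3), at most $(1-\pi_{r_0}-\xi^{11}/50)m$ pairs at $v$ are blocked at time $r_0$. By (I1), the neighbours of $v$ that are still active block at most $(\pi_{r_0}+\beta)m$ more. The claim follows.
\renewcommand{\qedsymbol}{$\boxdot$}
\end{proof}

\noindent\textbf{Finishing the packing.} During the first $c^3/\lambda$ rounds, only $O(c^3m^2)$ pairs are not free. Hence $|\phi_R\cap(A\times B)|\geq c^5m/4$ for all $A,B$ as in (T5) with $|A|,|B|\geq cm$.

Match $X_R$ with $Y_R$ arbitrarily. By Claim~\ref{slack}, for each matched $(v,y)$ there are at least $c^6m$ pairs $(u,x)\in\phi_R$ such that $u\notin N(v)$, and neither $(v,x)$ nor $(u,y)$ is forbidden or blocked. A \emph{switch} replaces such a $(u,x)$ by $(v,x)$ and $(u,y)$. Give the switches for each $(v,y)$ the uniform distribution.

Two switches clash if they use the same $(u,x)$ or create conflicting pairs. By (I1), the switches clashing with any given one have total probability $O(\beta/c^6)$. By~\eqref{eq:active}, the new pairs have expected total $\omega_{ij}$-weight $O(\beta/c^6)$. Thus Lemma~\ref{overload}, with $2\theta$ in place of $\theta$, gives switches without clashes that add at most $\tau/2$ to every $\omega_{ij}$. Performing them completes the proof.
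\end{proof}

\subsection{Rows and loose vertices}\label{sec:rows}
In this subsection, we decompose a graph $H$ with $\Delta(H)<a$. Set $\tau_0=10^{-7}$, and let
\[1/a\ll\zeta\ll\tau\leq\tau_0,\qquad\rho=4\zeta/\tau^2,\qquad\theta=\zeta^{1/3},\qquad L=\lceil1/\tau\rceil+1.\]

\begin{lemma}\label{rows}
There are disjoint sets $R_1^+,\dots,R_p^+\subset V(H)$, and a matching $M_i$ of non-edges in each $R_i^+$, with the following properties. Here $\zeta_i$ is the least defect in $R_i^+$, and $u_i=a-|R_i^+|+|M_i|$.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $\zeta_i\leq\zeta$, and the average defect in $R_i^+$ is at most $\rho$. Vertices in none of the sets have defect greater than $\zeta$.
\item Each vertex of $R_i^+$ has at least $(1-2\tau)a$ neighbours in $R_i^+$, and each other vertex has at least $\tau a/2$ non-neighbours there. At most $3\zeta_ia^2/\tau$ edges leave $R_i^+$.
\item $\zeta_ia/2\leq u_i\leq3\zeta_ia/\tau+1$ and $|M_i|\leq2u_i$.
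\end{enumerate}
Moreover, decreasing $\zeta$ only discards the sets with $\zeta_i>\zeta$.
\end{lemma}
\begin{proof}
Let $v$ have defect $z\leq\zeta$, and put $N=N[v]$ and $R_v=\{u:|N[u]\cap N|\geq(1-\tau)a\}$. Then $|N|\geq(1-z)a$, so $v\in R_v$. Also $\sum_{u\in N}(a-|N[u]\cap N|)\leq za^2$. This bounds the number of edges leaving $N$ and the number of ordered non-edges in $N$. It follows that $|N\setminus R_v|\leq za/\tau$ and $|R_v\setminus N|\leq2za$. These estimates give (R2) for $R_v$, with $z$ in place of $\zeta_i$, and show that $R_v$ contains $\bar e\leq2za^2$ ordered non-edges.

Suppose that $\df(w)\leq\zeta$ and $R_v\cap R_w\neq\varnothing$, so $|N[v]\cap N[w]|\geq(1-2\tau)a$. Between this intersection and $N[w]\setminus N[v]$ there are at most $\zeta a^2$ edges and at most $\zeta a^2$ non-edges. Hence $|N[w]\setminus N[v]|\leq\tau a/2$, and $w\in R_v$. Now go through the vertices $v$ of defect at most $\zeta$ in increasing order of defect, and select $R_v$ whenever $v$ is not yet covered. The selected sets are disjoint, and $v$ has the least defect in its set.

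Each vertex of $R_v$ has at most $3\tau a$ non-neighbours there, so we can greedily find a matching $M_i$ of $\lceil3\bar e/a\rceil$ non-edges. The degree bound gives $|R_v|-a\leq\bar e/a$, so $u_i\geq\max\{a-|R_v|,0\}+2\bar e/a$. At least $|R_v|^3-3|R_v|\bar e$ ordered triples in $R_v$ contain no non-edge. Thus the average defect in $R_v$ is at most $(a^2-|R_v|^2+3\bar e)/a^2\leq2u_i/a$. Together with the earlier estimates, this proves (R1) and (R3).
\end{proof}

Call a vertex \emph{loose} if it is outside all $R_i^+$. Also declare one end of each non-edge in $M_i$ to be loose, chosen arbitrarily, and call the other end its \emph{partner}. Let $X$ be the set of loose vertices and $m=|X|$. The \emph{rows} are the sets $R_i=R_i^+\setminus X$, which have size $a-u_i\leq a$.

If $v$ is outside all the sets and has at least $\tau a$ neighbours in $R_i^+$, we give $v$ a partner in $R_i$ as well. For each $i$, this concerns at most $3\zeta_ia/\tau^2$ vertices. By (R2), we can choose these partners greedily, each with at most $\tau^3a$ neighbours outside its $R_i^+$, so that the sets
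\[\hat v=\{v\}\cup\{\text{partners of }v\},\qquad v\in X,\]
are independent and disjoint. The greedy choice can avoid any $o(a)$ prescribed vertices in each row. Note that $|\hat v|\leq L$.

Let $\hat X=\bigcup_v\hat v$ and $R_i^-=R_i^+\setminus\hat X$. Then $|R_i^+\setminus R_i^-|$ is at most $\rho a$, and is $O_\tau(u_i)$. Define $f_i(u)=1$ for $u\in R_i^+$, and $f_i(u)=d(u,R_i^-)/a$ otherwise. Define $f_i^+\geq f_i$ in the same way with $d(u,R_i^+)$. Then $\sum_if_i^+(u)\leq2$, and
\begin{equation}\label{eq:f}
f_i(\hat X)\leq\rho a,\qquad f_i(\hat v)\leq3,\qquad f_i(\hat v)\leq4\tau\ \text{ if $v$ has no partner in }R_i.
\end{equation}

We now contract the sets $\hat v$ and add some edges. The added edges are inspired by the sorted grouping of Shmoys and Tardos~\cite{ST}.

\begin{lemma}\label{J}
There is a graph $J$ on $X$ with $\Delta(J)<a$, all of whose vertices are $\zeta^3$-sparse, such that $vw\in E(J)$ whenever $H$ has an edge between $\hat v$ and $\hat w$. Moreover, for each $i$ and each independent set $I$ of $J$, the numbers $f_i(\hat v)$ with $v\in I$, with a largest one omitted, have sum of squares at most $8\rho$.
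\end{lemma}
\begin{proof}
Start with the required edges. For each $i$, list $X$ as $v_1,v_2,\dots$ in decreasing order of $f_i(\hat v)$, and add an \emph{extra} edge $v_kv_l$ whenever $0<l-k\leq f_i(\hat v_l)a/8$. If $v_k$ and $v_l$ are consecutive members of $I$, then $f_i(\hat v_l)^2a/8\leq\sum_{k<h\leq l}f_i(\hat v_h)$. With~\eqref{eq:f}, this gives the last assertion.

Since $f_i(\hat v_l)\leq\rho a/l$, row $i$ adds at most $\min\{f_i(\hat v)/4,\sqrt\rho\}a$ to the degree of $v$. If $v$ has no partner, its edges to the sets $R_i^-$ are not represented in $J$, so $d_J(v)\leq a-1-\frac34a\sum_if_i(v)$. A loose end of $M_i$ has degree at most $6\tau a$. For any other $v$, each row containing a partner saves at least $(\tau-\rho)a$ edges and costs at most $(2\tau^3+\rho+\sqrt\rho)a$, so $d_J(v)\leq(1-\tau/2)a$.

Call $v$ \emph{low} if $d_J(v)\leq(1-\zeta/100)a$. A vertex that is low, or has at least $\zeta a/100$ low neighbours, is $\zeta^3$-sparse. A vertex that is not low has no partner and at most $\zeta a/100$ extra edges. Thus every remaining $v$ satisfies $2e_J(N_J(v))\leq2e_H(N_H(v))+\zeta a^2/10$, and is $\zeta^3$-sparse by (R1).
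\end{proof}

Let $U=\sum_iu_i=pa-n+m$. Along a subsequence, $H$ has one of the following three types.
\[\text{A: }m/a\to\infty.\qquad\text{B: }m=O(a)\text{ and }U/a\to\infty.\qquad\text{C: }m+U=O(a).\]
In type C, we always decrease $\zeta$ as follows. By (R3), $\sum_k2^{-k}|\{i:\zeta_i>2^{-k}\}|\leq2\sum_i\zeta_i=O(1)$. Discarding a row creates at most $a$ new loose vertices. So, after passing to a subsequence, we can replace $\zeta$ by a smaller constant $2^{-k}$ for which $\zeta m\leq\tau^6a$. Lemma~\ref{J} and the Cauchy--Schwarz inequality then give
\begin{equation}\label{eq:C}
\sum_{v\in I}f_i(\hat v)\leq\max_{v\in I}f_i(\hat v)+\tau\quad\text{for every independent set $I$ of $J$ with }1\leq|I|\leq m/a+3.
\end{equation}

We decompose $F$ in the same way, always with $\tau=\tau_0$. This gives \emph{columns} $C_j^-\subset C_j\subset C_j^+$ for $j\in[q]$, with $|C_j|=b-u'_j$, and functions $g_j\leq g_j^+$. Other objects receive a subscript $H$ or $F$ when necessary.

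\subsection{Few loose vertices}\label{sec:few}
In this subsection, we prove the colouring lemma needed for type C. Its core is a stability version of the Hajnal--Szemer\'edi Theorem. Results of this kind are known~\cite{GHH,KM}. We prove the form we need by the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS}.

\begin{lemma}\label{few}
Fix $\xi>0$ and $\alpha\geq0$, and let $a\to\infty$. Let $J$ have $m=(\alpha+o(1))a$ vertices, all $\xi$-sparse, with $\Delta(J)<a$. Let $\ell_1,\dots,\ell_t$ be non-negative integers with sum $m$, where $t=(1+o(1))a$ and $|\ell_j-\alpha|\leq1$. Assume the following.
\begin{itemize}
\item If $\alpha$ is an integer, then all but $o(a)$ of the $\ell_j$ equal $\alpha$.
\item If all the $\ell_j$ equal $2$, then $t\geq a$.
\item Each vertex \emph{dislikes} $o(m)$ indices, and each index is disliked by $o(m)$ vertices.
\end{itemize}
Then $J$ has a partition into independent sets $I_j$ of size $\ell_j$, such that no vertex of $I_j$ dislikes $j$.
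\end{lemma}
\begin{proof}
Every set of $(1-\xi/20)a$ vertices spans at least $\xi a^2/100$ non-edges, as otherwise a vertex of maximum degree in it would not be $\xi$-sparse. Choosing $k-1$ vertices greedily and then a non-edge, we see that for every fixed $k\geq1$,
\begin{equation}\label{eq:ind}
\text{any $(k-o(1))a$ vertices contain $\Omega(a^{k+1})$ independent $(k+1)$-sets.}
\end{equation}

If a size occurs $\Omega(m)$ times, then classes of that size can be assigned to indices at the end by Hall's Theorem, so we may ignore their dislikes. This settles the case $\alpha<1$. Otherwise let $r=\lceil\alpha\rceil$. If $\alpha=r$, greedily remove the $o(a)$ \emph{rare} classes of size $r\pm1$, using~\eqref{eq:ind} and respecting dislikes. If $\alpha<r$, add a disjoint clique with one vertex for each $j$ with $\ell_j=r-1$, and decrease $\xi$ so that its vertices are sparse. It remains to split the resulting graph $J'$, whose order is $(r+o(1))a$ and is divisible by $r$, into independent $r$-sets. This is trivial if $r=1$.

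\medskip\noindent\textbf{Case I.} $r=2$. The complement $G$ of $J'$ has minimum degree at least $(1-o(1))a$. Suppose that it has no perfect matching, so some $G-S$ has at least $|S|+2$ odd components. One vertex from each gives a clique in $J'$, so $|S|\leq(1-\xi/20)a$. Hence all components have size $\Omega(a)$, which forces $|S|=O(1)$, and then $S=\varnothing$. Thus $G$ has two odd components, each of order $(1+o(1))a$.

This is impossible if we added a clique. If no rare class was removed, it is excluded by $t\geq a$ and Dirac's Theorem. So take a rare class, which has size $1$ or $3$, and match its vertices to distinct non-neighbours in $J'$. Exactly one component now has an odd number of vertices left. Choose the rare class anew from it, and apply Dirac's Theorem in both components.

\medskip\noindent\textbf{Case II.} $r\geq3$. Let $\gamma\ll\delta\ll\xi,1/r$. Given a vertex $v$ and an independent set $I$ with $|I|<r$, an \emph{absorber} is an independent $r$-set $Q$ disjoint from $I+v$, such that $I+u$ and $Q-u+v$ are independent for some $u\in Q$. There are $\Omega(a^r)$ absorbers: choose $u$ outside $N[I]$, and apply~\eqref{eq:ind} with $k=r-2$ outside $I\cup N[u]\cup N[v]$. Random sampling, followed by deleting intersecting sets, gives at most $\gamma a$ disjoint independent $r$-sets that include at least $\gamma^2a$ absorbers for each $(v,I)$. Set them aside. It suffices to cover all but $o(a)$ of the other vertices, since the absorbers then turn the leftover vertices into independent $r$-sets one vertex at a time.

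Say $rk$ vertices remain, so $a\leq(1+2\gamma)k$. By Lemma~\ref{frp}, we only need a distribution on their independent $r$-sets with uniform vertex marginals and point masses at most $Ka^{-r}$, where $1/K\ll\delta$. Suppose there is none. By separation, there are vertex weights of mean zero such that every distribution obeying the bound on point masses has negative expected weight. Arrange the weights as a non-increasing step function $w$ on $(0,r]$ with steps of length $1/k$, scaled so that $\int|w|=1$. Let $\mu_i=\int_{i-1}^iw$. The concave function $\int_0^xw$ has maximum $1/2$, so $\mu_1\geq1/(2r)$. As $\mu_r\leq0$, some $j<r$ has $\mu_j-\mu_{j+1}\geq1/(2r^2)$.

Build an independent set by choosing each vertex uniformly from the $\delta k$ heaviest available vertices. The $i$th vertex has expected weight at least $T_i$, where $T_1=\frac1\delta\int_0^\delta w$ and $T_i=w(i-1+2\delta)$ for $i\geq2$. Hence $\sum T_i<0$. Put $\xi'=\xi/100$. Since $-2\leq w\leq1$ on $[1,r-1/2]$, monotonicity gives
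\[\mu_i\leq T_i+6\delta-\xi'\left(T_i-w(i-\xi')\right).\]
Summing, we obtain $0\leq T_i-w(i-\xi')\leq6r\delta/\xi'$ for all $i$.

Now replace steps $j$ and $j+1$ by choosing a uniformly random non-edge among the $(1-2\xi')k$ heaviest available vertices. There are $\Omega(\xi a^2)$ choices, and both ends have weight at least $w(j-\xi')$. The expected total weight is at least $\mu_j-\mu_{j+1}-O(r\delta/\xi')>0$, a contradiction.
\end{proof}

\subsection{Slots and cells}\label{sec:slots}
In this subsection, we explain how to place the loose vertices of $H$, and how to finish a packing. The constants $\tau,\rho,\theta,L$ are those of $H$.

A \emph{cell} is an element $(i,j)$ of $[p]\times[q]$. Its \emph{load} under a set $\Pi$ of pairs is $\sum_{(u,z)\in\Pi}f_i(u)g_j(z)$. Let $\eta\to0$ sufficiently slowly. Column $j$ is \emph{usable} if $u'_j\leq\eta^3b$. A vertex of a usable column is \emph{good} if it is not covered by the matching of non-edges and has at most $\eta^2b$ neighbours outside $C_j^+$. By (R2) and (R3), $O(\eta^3b^2)$ edges leave such a $C_j^+$, so all but $o(b)$ of its vertices are good. Make the same definitions for rows.

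\begin{lemma}\label{slots}
Let $1\leq\ell=o(b)$. Suppose that we want at most $\ell$ \emph{slots} in each usable column, each an $L$-subset of its own prescribed set of at least $b/4$ good vertices in that column. We can choose disjoint slots so that each is joined by edges to fewer than $\eta\ell$ slots in other columns, and $\sum_Sg_j^+(S)\leq3L\ell$ for all $j$.

Moreover, give the choices for each slot the uniform distribution. We can also ensure~\eqref{eq:over} for any family of non-negative functions on the choices whose values are $o(1)$ and whose sum at each choice is $O(1)$.
\end{lemma}
\begin{proof}
Each vertex lies in at most $4L\ell/b$ slots in expectation. So the choices intersecting a given one have total probability $o(1)$, and those in other columns joined to it have total probability $\nu=O(\eta^2\ell)$. Let $h=\lceil\eta\ell\rceil$. The sets consisting of a choice and $h$ choices joined to it from other columns form a $\kappa$-light family, where $\kappa=(h+1)2^{h+1}\nu^h/h!=o(1)$. Add to the given functions the restriction of each $g_j^+$ to slots outside column $j$, and apply Lemma~\ref{overload}.
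\end{proof}

To \emph{place} $v\in X_H$ in a slot $S$, we map $\hat v$ injectively into $S$. This creates a \emph{main pair} containing $v$, and possibly some \emph{partner pairs}. A partner pair in $R_i\times C_j$ \emph{claims} the cell $(i,j)$. We use two methods, each of which produces a partial packing.

\medskip\noindent\textbf{Placing by packing.} Let $\ell\to\infty$. In the \emph{slot graph}, two slots are adjacent if they belong to the same column or are joined by an edge of $F$. Suppose that there are $(1+o(1))a\ell$ slots, and at least $m_H$. Pad $J_H$ with isolated dummy vertices until its order is the number of slots. The slot graph has maximum degree at most $(1+o(1))\ell$, so Lemma~\ref{nibble} packs it with $J_H$, using the functions $f_i(\hat v)$ and $g_j^+(S)$. Place the loose vertices accordingly.

An unclaimed cell $(i,j)$ then has load at most $5\tau$. Indeed, the vertices placed in column $j$ are independent in $J_H$, and by~\eqref{eq:f} the one with the largest $f_i(\hat v)$ contributes at most $4\tau$. For the others, $f_i(\hat v)g_j^+(S)\leq L\sqrt{8\rho}\leq\theta$ by Lemma~\ref{J}. For slots outside the column, $g_j^+(S)=o(1)$. So all remaining contributions sum to at most $\omega_{ij}(\phi)\leq\tau$.

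\medskip\noindent\textbf{Placing by classes.} Let $H$ have type C. Suppose that some usable columns are assigned disjoint independent sets of $J_H$, each of size at most $m_H/a+3$. Use Lemma~\ref{slots} to choose a slot $S$ for each assigned vertex $v$ in its column. As $\ell=O(1)$, no edge joins slots in different columns.

Include the functions $f_i(\hat v)g_j^+(S)$, restricted to slots outside column $j$. If $e_j$ edges leave $C_j^+$, then by~\eqref{eq:f} and~\eqref{eq:C} this function has expected total at most $16Le_j/b^2$. That is at most $\tau/100$ if column $j$ is usable or if $\tau=\tau_0$. In either case,~\eqref{eq:C} shows that an unclaimed cell $(i,j)$ has load at most $6\tau$.

\medskip
The next lemma fills the cells once their loads are under control.

\begin{lemma}\label{grid}
Let $\Pi$ be a set of pairs, with each vertex in at most $101$ of them. Let $A_i\subset R_i$ and $B_j\subset C_j$ have sizes at least $a/7$ and $b/7$. Let $\mathcal C$ be a set of cells, each with load at most $10^3\tau_0$, having at most $|A_i|$ cells in row $i$ and at most $|B_j|$ in column $j$. Then there is a partial packing consisting of one pair from $A_i\times B_j$ for each $(i,j)\in\mathcal C$, none of which conflicts with a pair of $\Pi$.
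\end{lemma}
\begin{proof}
Call a pair in one of these products \emph{bad} if it conflicts with $\Pi$. A cell of load $\Lambda$ contains at most $\Lambda ab$ bad pairs in $R_i^-\times C_j^-$, and at most $2\tau_0ab$ others. Next fix $u\in A_i$. The pairs $(w,z)\in\Pi$ with $w\notin R_i^+$ make at most $202\tau_0ab$ pairs at $u$ bad, by (R2). Those with $w\in R_i^+$ have $f_i(w)=1$, so they make at most $1001\tau_0b$ pairs at $u$ bad in each of at most $a$ cells. By symmetry, every cell and every vertex is involved in at most $1300\tau_0ab$ bad pairs.

Add dummy cells as necessary, and choose a random bijection from the cells of each row to $A_i$, and from the cells of each column to $B_j$. A pair is chosen with probability at most $50/(ab)$, even given the pair chosen in another cell. By (R2), each pair conflicts with at most $4\tau_0ab$ pairs in other cells. Consider the events that a bad pair, or two conflicting pairs, are chosen. Those mentioning a given cell or vertex have total probability at most $50\cdot1304\tau_0<1/32$, so Lemma~\ref{perm} applies.
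\end{proof}

\subsection{Both defects small}\label{sec:dense}
\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Decompose both graphs with $\tau=\tau_0$. By (R1) and (R3), $m_H,m_F,U_H,U_F$ are $o(n)$, and we let $\eta\to0$ so slowly that they are $o(\eta^3n)$. By symmetry, assume that either $H$ has type B, or neither graph has type B and $m_H\leq m_F$.

Call a row \emph{open} if it is usable. Call column $j$ \emph{open} if it is usable and
\[\sum_{x\in C_j}d(x,\hat X_F)\leq m_Fb/(\eta a).\]
These sums add up to at most $Lm_Fb$, so there are $(1+o(1))a$ open columns and $(1+o(1))b$ open rows. The sum for column $j$ is also $O(u'_jb)$. Therefore, for a row or column that is not open,
\begin{equation}\label{eq:closed}
u_i\geq3(m_F+1)/b,\qquad\text{and}\qquad u'_j\geq3(m_H+1)/a\ \text{ unless $H$ has type B}.
\end{equation}

We will place $\ell_j$ loose vertices of $H$ in column $j$, and then $k_i$ loose vertices of $F$ in row $i$, using only open rows and columns. If $H$ has type B, we place its loose vertices \emph{before} Step 1, by the method of Step 2. The $\ell_j$ are then given, and satisfy $\ell_j\leq\ell$, where $\ell\to\infty$ so slowly that $\ell=o(U_H/a)$ and $\ell\leq\log\min\{a,b\}$. If $F$ also has type B, we do the same for $F$ next.

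\medskip\noindent\textbf{Step 1: choosing the cells.} We find the remaining numbers $\ell_j,k_i$, and a set $\mathcal C$ with $|R_i|-k_i$ cells in row $i$ and $|C_j|-\ell_j$ cells in column $j$.

Let $z=\min\{1,(m_H+1)(m_F+1)/(n+1)\}$. Put $x_j=\mu|C_j|$ for open columns and $x_j=0$ otherwise, with $\mu$ chosen so that $\sum x_j=m_H+1-z$. If $H$ has type B, use all columns in this definition. Define $y_i$ and $\nu$ symmetrically, with $\sum y_i=m_F+1-z$. The numbers $|R_i|-y_i$ sum to $n^*=n-m_H-m_F-1+z$, and so do the numbers $|C_j|-x_j$. Set
\[N_{ij}=(|R_i|-y_i)(|C_j|-x_j)/n^*.\]
We have $1-\mu\leq n^*/(n-m_F)$ and $1-\nu\leq n^*/(n-m_H)$. The exact degree condition and the choice of $z$ give
\[ab\,n^*\leq(n+1)n^*\leq(n-m_H)(n-m_F).\]
By~\eqref{eq:closed}, every column satisfies $|C_j|-x_j\leq(1-\mu)(b-u'_j/2)$, and similarly for rows. Hence
\begin{equation}\label{eq:N}
\frac12\leq N_{ij}\leq\left(1-\frac{u_i}{2a}\right)\left(1-\frac{u'_j}{2b}\right)\leq1-\frac{u_i}{4a}-\frac{u'_j}{4b}.
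\end{equation}

If $H$ has type B, replace $x_j$ by $x'_j=\ell_j+(1-z)/q$, and add $(x_j-x'_j)u_i/U_H=o(u_i/a)$ to $N_{ij}$. This preserves the row sums, and makes the column sums $|C_j|-x'_j$. Do the same for $F$ if it has type B. By~\eqref{eq:N}, all entries stay in $[0,1]$.

Extend $N$ by $N_{00}=z$, $N_{0j}=x_j$, and $N_{i0}=y_i$. All row and column sums are now integers. As $z>0$, Lemma~\ref{round} gives a rounding with $N_{00}=1$. Its entries give $\ell_j$, $k_i$, and the indicator of $\mathcal C$, with $\sum\ell_j=m_H$ and $\sum k_i=m_F$. In type B, these sums force the rounded values to equal the given ones. In type A, $\ell_j=(1+o(1))m_H/a$ on open columns.

In type C, assume that $m_H/a\to\alpha$, so $x_j=\alpha+o(1)$ on open columns. We arrange the numerical hypotheses of Lemma~\ref{few}, and do the same for $F$ if it has type C. If $\alpha$ is an integer, mark the entries $x_j\geq\alpha$ when rounding. Then only $o(a)$ open columns have $\ell_j\neq\alpha$. Finally, suppose that there are fewer than $a$ open columns and all have $\ell_j=2$. Then $pa\geq n-m_H\geq ab-2a+1$, so $p\geq b-1$. Thus an open column $j$ has a cell $(i,j)\notin\mathcal C$. Add this cell, and remove a cell $(i,j')\in\mathcal C$ in another open column. This changes $(\ell_j,\ell_{j'})$ to $(1,3)$ and preserves all other counts.

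\medskip\noindent\textbf{Step 2: placing the loose vertices.} We first describe a procedure for $H$, which will also be used with the graphs exchanged. Suppose that each open column has at least $b/2$ \emph{permitted} good vertices outside $\hat X_F$. Suppose that each loose vertex is \emph{barred} from $o(b\min\{a,m_H\})$ of them, and that each permitted vertex is barred to $o(m_H)$ loose vertices. We place $X_H$ in permitted vertices, respecting the bars, so that unclaimed cells have load at most $6\tau_0$.

In type A, take $\ell_j$ slots in column $j$. In type B, take $\ell$ slots in every open column. Let $m'$ be the number of slots. For each $v$, include in Lemma~\ref{slots} the function equal to $1/m'$ on slots containing a vertex barred to $v$. Then $v$ is barred from $o(m')$ slots, and each slot is barred to $o(m')$ loose vertices. Declare these pairs forbidden, and place by packing.

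In type C, say that $v$ dislikes an open column if it is barred from more than $b/4$ permitted vertices there. Lemma~\ref{few} gives classes of sizes $\ell_j$, and we place by classes, using only vertices that are not barred.

Apply this first to $H$, with no bars. Permit the good vertices outside $\hat X_F$ with at most $4m_F/(\eta a)$ neighbours in $\hat X_F$, of which there are enough by Markov's inequality. We can ensure that every $y\in X_F$ has $o(\min\{b,m_F\})$ edges from $\hat y$ to the slots. If $m_F<\sqrt a$, there are no such edges. Otherwise, include the functions $e(\hat y,S)/\min\{b,m_F\}$ in Lemma~\ref{slots}. Their values and expected totals are $o(1)$, and their sum at each choice is at most $L$.

Now apply the procedure to $F$, permitting all good vertices of open rows outside $\hat X_H$. Bar $y\in X_F$ from $u$ if a pair in $\{u\}\times\hat y$ conflicts with an existing pair. Each $y$ is barred from $o(a\min\{b,m_F\})$ vertices. Each permitted $u$ has at most $2\eta^2a$ neighbours in $\hat X_H$, so it is barred to at most $8\eta m_F$ loose vertices. Thus the procedure applies, and the two placements together form a partial packing.

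\medskip\noindent\textbf{Step 3: filling the cells.} Keep all main pairs. For each claimed cell of $\mathcal C$, keep exactly one partner pair claiming it, and discard all other partner pairs. Every row now has at least $a/2$ uncovered vertices, exactly as many as it has unclaimed cells in $\mathcal C$. The same holds for columns, with $b/2$. These cells have load at most $12\tau_0$, so Lemma~\ref{grid} completes the packing.
\end{proof}

\subsection{One defect small}\label{sec:mixed}
Here $F$ has linearly many loose vertices, and may have very few columns. To leave room for Lemma~\ref{grid}, we postpone the exact positions of these loose vertices using Montgomery's template.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Let $\df(F)\to2\gamma>0$, and choose constants
\[\zeta'\ll\tau'\ll\eps\ll\zeta\ll1/D\ll\gamma,\tau_0.\]
Decompose $H$ with parameters $\zeta',\tau'$, so that $m_H=o(n)$ and $p=(1+o(1))b$. Apply Lemma~\ref{rows} to $F$ with parameters $\zeta,\tau_0$, but do not yet choose the loose ends or the partners. The constants $\rho,\theta,L$ now refer to $F$. By (R1), at least $\gamma n$ vertices lie outside all $C_j^+$.

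Let $\ell=\lceil m_H/a\rceil$ if $H$ has type A, and $\ell=\lceil\sqrt b\rceil$ otherwise. Let $\eta\to0$ so slowly that $\ell+\sqrt b=o(\eta^3b)$. There are $t\leq(1-\gamma/2)a$ usable columns. Put $s=b-p$. Since rows have size at most $a$ and $n\geq ab-1$,
\begin{equation}\label{eq:s}
m_H\geq sa-1.
\end{equation}

\noindent\textbf{Step 1: the loose vertices of $H$.} We place $X_H$ so that the following hold, where $W$ is the set of vertices used in $F$ and loads are computed with $g_j^+$.
\begin{enumerate}[label=(P\arabic*)]
\item Each usable column receives at least $s$ loose vertices, all at good vertices.
\item Each unclaimed cell in a usable column has load at most $\tau_0$.
\item Each vertex of $F$ has $O(\ell+\sqrt b)$ neighbours in $W$.
\end{enumerate}

Let $V^*$ consist of the vertices outside the usable $C_j^+$ that have at most $\eta b$ neighbours in their union. Then $|V^*|=(a-t)b+o(n)$. We will also use single vertices of $V^*$ as slots, belonging to no column. A loose vertex placed in one creates only its main pair.

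Suppose first that $H$ has type A or $s\leq0$. Choose $\ell$ slots in each usable column by Lemma~\ref{slots}, including the functions $d(y,S)/b$ for $y\in V(F)$. Next, sample each vertex of $V^*$ with probability $(1+\delta)\ell/b$, where $\delta\to0$ sufficiently slowly. Delete each sampled vertex that
\begin{itemize}
\item has more than $(1+2\delta)\ell$ sampled neighbours, or is joined to more than $\eta\ell$ column slots; or
\item is joined to a column slot with more than $\eta\ell+\sqrt\ell$ sampled neighbours; or
\item lies in a sampled overload for the functions $d(y,\cdot)/b$ and the $g_j^+$ with $j$ usable.
\end{itemize}
Each column slot has $O(\eta^2b)$ neighbours in $V^*$. By the Chernoff and Markov inequalities and Lemma~\ref{overload}, the expected fraction deleted is $o(\delta)$. So we can retain enough single slots to make the total number of slots $m_H$ in type A, and $a\ell$ otherwise.

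The slot graph has maximum degree at most $(1+o(1))\ell$, and the single slots add $o(\ell)$ to the total of $g_j^+$ for each usable $j$. Place by packing, using these $g_j^+$ only. This gives (P2) and (P3). Property (P1) is trivial if $s\leq0$, and in type A it follows from~\eqref{eq:s}, as all slots are used.

Otherwise $m_H=O(a)$ and $s\geq1$. Then $U_H=pa-n+m_H\leq m_H$, so $H$ has type C. Partition $J_H$ into $a$ classes by Lemma~\ref{hs}. By~\eqref{eq:s}, some $a-1$ of them have size at least $s$. Assign $t$ of these at random to the usable columns. By McDiarmid's inequality and a union bound over the $O(a)$ vertices, we may assume that the other classes induce a graph with maximum degree at most $a-t+o(a)$, in which all vertices are $(\zeta')^3/2$-sparse with respect to this bound.

Place the assigned vertices by classes, again including the functions $d(y,S)/b$. Remove from $V^*$ the $o(n)$ neighbours of their slots, and choose $(a-t)\ell$ single slots as above. Place the other vertices in these by packing, with $a-t+o(a)$ in the role of $a$. Again (P1)--(P3) hold.

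\medskip\noindent\textbf{Step 2: choosing the cells.} By (P3) and (R2), $g_j^+(W)=O(\ell+\sqrt b)$ for all $j$, and in particular $|W\cap C_j^+|=o(b)$. Complete the decomposition of $F$. For each matched non-edge meeting $W$, take its loose end in $W$, and choose all the greedily selected partners outside $W$. Then $X'=X_F\setminus W$ has size $m'\geq\gamma n/2$, and $\hat y\cap W=\varnothing$ for all $y\in X'$.

Call a cell \emph{spoilt} if its column is not usable and its load exceeds $\tau_0$. Summing loads shows that each column has $O(\ell+\sqrt b)=o(\eta^3b)$ spoilt cells, and, by~\eqref{eq:f}, each row has at most $\tau'a$. Let $b_j$ count the vertices of $C_j$ not covered by main pairs. Column $j$ has at least $b_j$ unspoilt cells. For usable columns this follows from (P1), and for the others from $u'_j>\eta^3b$ and~\eqref{eq:s}.

Spread weight $b_j$ evenly over the unspoilt cells of column $j$, and round by Lemma~\ref{round}. This gives a set $\mathcal C$ with $b_j$ cells in column $j$. Define $k_i$ so that $\mathcal C$ has $|R_i|-k_i$ cells in row $i$. Since $\sum|R_i|=n-m_H=m'+\sum b_j$, we have
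\[\sum_ik_i=m',\qquad k_i=m'/b\pm5\tau'a.\]
Keep one partner pair for each claimed cell of $\mathcal C$, discard the other partner pairs, and remove the claimed cells from $\mathcal C$. If $h_i$ cells remain in row $i$, then that row has $k_i+h_i\geq(1-2\tau')a$ uncovered vertices.

\medskip\noindent\textbf{Step 3: the loose vertices of $F$.} Let $r=\lfloor a/5\rfloor$. Among the uncovered vertices of row $i$, we choose $k_i$ sets called \emph{cores}, and a set $Z_i$ with $|Z_i|\geq\max\{r,h_i\}$, such that
\begin{equation}\label{eq:sdr}
\text{the cores have distinct representatives avoiding any given $h_i$ vertices of $Z_i$.}
\end{equation}
If $h_i\geq r$, take $k_i$ singletons and let $Z_i$ be the rest. Otherwise $k_i\geq3r$. Take the graph from Lemma~\ref{template} with parameter $r$, delete $r-h_i$ vertices from $Z$, and identify the rest of $Y\cup Z$ with uncovered vertices of the row. Let $Z_i$ be what remains of $Z$. The cores are the $3r$ neighbourhoods of vertices in $P$, and the remaining $k_i-3r$ singletons.

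Apply Lemma~\ref{expander} between the cores and $Z_i$. Define a slot in row $i$ to be a core together with its neighbours in this bipartite graph. These slots may overlap, but each has at most $2D$ vertices, and each vertex lies in at most $2D$ of them. By (R2) and $\tau'\ll\eps$, the slot graph has maximum degree at most $(1+\eps)m'/b$. Forbid $y\in X'$ from a slot $S$ if a pair in $S\times\hat y$ conflicts with an existing pair. By (P3), each $y$ is forbidden from $o(n)$ slots. Each row vertex has at most $3\tau'a$ neighbours in $\hat X_H$, so each slot is forbidden to at most $6D\tau'ab\leq\eps m'$ loose vertices.

Apply Lemma~\ref{nibble} to $J_F[X']$ and the slot graph, with $\tau_0$ and $D^2$ in place of $\tau$ and $L$. On the slots use the functions $f_i^+(S)$. On $X'$ use the functions $g_j(\hat y)$, and one more function, equal to $\theta^2/(2\rho a)$ on the at most $2\rho ab$ vertices having partners and zero elsewhere. This last function ensures that each row receives at most $2\rho a/\theta^2\leq|Z_i|/D$ vertices having partners. By Lemma~\ref{expander} and Hall's Theorem, all their partners can be mapped to distinct vertices of $Z_i$, each within the appropriate slot. Once more, keep one partner pair for each cell of $\mathcal C$ that they claim, discard the others, and remove these cells from $\mathcal C$.

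\medskip\noindent\textbf{Step 4: filling the cells.} Let $\Pi$ consist of all pairs kept so far, and all pairs $(u,y)$ with $y\in X'$ and $u$ in the core assigned to $y$. Each vertex lies in at most $101$ of these pairs.

A remaining cell $(i,j)\in\mathcal C$ has load at most $\tau_0$ from Step 1. Among the $y$ assigned to row $i$, the one with the largest $g_j(\hat y)$ adds at most $400\tau_0$. Every other $y$, with slot $S$, has $g_j(\hat y)f_i^+(S)\leq\theta$. This follows from Lemma~\ref{J} if $S$ is in row $i$, and from $f_i^+(S)\leq4D\tau'$ otherwise. Hence the other vertices add at most $\tau_0$ in total.

Apply Lemma~\ref{grid}, with $A_i$ and $B_j$ the uncovered parts of $Z_i$ and $C_j$. These have sizes at least $a/7$ and $b/7$. Afterwards all column vertices are covered, and exactly $h_i$ vertices of $Z_i$ have been used in Steps 3 and 4. By~\eqref{eq:sdr}, we can map the vertices of $X'$ to distinct uncovered vertices in their cores. The new pairs lie in $\Pi$, so they do not conflict with those from Lemma~\ref{grid}. All other conflicts were excluded in Step 3. This completes the packing, and with it the proof of Theorem~\ref{thm:main}.
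\end{proof}

\end{document}
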